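\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{rema}[prop]{Remark}
\newcommand{\R}{\mathbb R}

\begin{document}
\title[Non-differentiable entire solutions]{Non-differentiable entire solutions of Hessian equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we construct entire viscosity solutions of $\sigma_k(D^2u)=1$ in $\R^n$ which are not differentiable, for every $k\geq 3$ and $n\geq\max\{7,2k-2\}$. Hence the regularity of entire solutions of the Monge-Amp\`ere equation does not extend to Hessian equations. The main tool is a homogeneous solution of $\sigma_k=0$ which vanishes at a critical rate along a subspace.
\end{abstract}

\maketitle

\section{Introduction}

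This paper concerns the regularity of entire solutions of
\begin{align}\label{Eq}
\sigma_k(D^2u)=1\quad\text{in }\R^n,
\end{align}
where $\sigma_k(M)$ is the $k$-th elementary symmetric function of the eigenvalues of a symmetric matrix $M$. It is the Poisson equation for $k=1$ and the Monge-Amp\`ere equation for $k=n$.

The local theory is well understood. For $k=2$, interior $C^2$ estimates were proved by Warren and Yuan \cite{WY} for $n=3$, by Shankar and Yuan \cite{SY2} for $n=4$, and recently in \cite{All} for all $n$. For $k\geq 3$ they fail, by the examples of Pogorelov \cite{Pog} and Urbas \cite{Urbas}; see Caffarelli \cite{Caf} for examples which are only Lipschitz.

These examples are local. Pogorelov's solution exists only in a slab, see \cite[Remark 1.5]{HJ}, and for $k=n$ no singular solution can be defined on the whole space. Indeed, every entire convex viscosity solution of $\det D^2u=1$ is a quadratic polynomial, see Caffarelli and Li \cite{CL}. The complex Monge-Amp\`ere equation behaves differently, as it has explicit singular entire solutions, see He \cite{He}.

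For $3\leq k\leq n-1$, entire solutions have been studied under growth or convexity conditions. Hu and Jiao \cite{HJ} showed that a viscosity solution with $u\geq b|X|^2-B$, $b>0$, is quadratic. Zhou and Zhu \cite{ZZ} reached the same conclusion for convex $C^2$ solutions. For semi-convex solutions it was conjectured by Chang and Yuan \cite{CY}, and it is known for $k=2$ \cite{SY1}. Without such conditions, Warren \cite{Warren} found non-polynomial solutions for $n\geq 2k-1$. His solutions are smooth.

\medskip

This leaves the question whether an entire solution of (\ref{Eq}) must be smooth. To our knowledge, it was open for every $3\leq k\leq n-1$. We give a negative answer for each $k\geq3$, starting from dimension seven.

Let $\Gamma_k=\{M:\sigma_1(M)>0,\dots,\sigma_k(M)>0\}$. A $C^2$ function is admissible if its Hessian lies in $\Gamma_k$. A continuous function $u$ is a viscosity solution of (\ref{Eq}) if the following holds at each point. Every $C^2$ function touching $u$ from above is admissible and has $\sigma_k\geq 1$ there, and every admissible function touching $u$ from below has $\sigma_k\leq1$ there.

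\begin{theo}\label{Main}
Let $k\geq 3$ and $n\geq \max\{7,2k-2\}$. There is a locally Lipschitz viscosity solution $u$ of (\ref{Eq}) with polynomial growth, a subspace $E$ of dimension $n-k+1$ and a constant $c>0$ such that
\begin{align*}
u=0\ \text{ on }E,\qquad u\geq c\,\mathrm{dist}(\cdot,E)\ \text{ in a neighbourhood of }E.
\end{align*}
In particular, $u$ is not differentiable at any point of $E$.
\end{theo}

Our solution is a limit of smooth ones. Therefore the interior $C^2$ estimate cannot be rescued by asking that the solution exist, with controlled growth, on a very large ball.

\begin{theo}\label{Balls}
For $k$ and $n$ as above, there are constants $C,N$ and smooth admissible solutions $u_j$ of $\sigma_k(D^2u_j)=1$ in $B_j$, $j\geq1$, such that $|u_j|\leq C(1+|X|^N)$ and $\sup_{B_\epsilon}|D^2u_j|\to\infty$ for every $\epsilon>0$.
\end{theo}

The number seven has a formal explanation. Insert $|x|^{2-2/k}g(z)^{2/k-1}$ into (\ref{Eq}), with $x\in\R^{k-1}$ and $z\in \R^{n-k+1}$. The leading term as $x\to0$ gives $-\Delta g=cg^{k-1}$. This equation has positive entire supersolutions only if $(k-2)(n-k-1)>2$, which forces $n\geq7$. We do not prove regularity for $n\leq 6$, and the range $k<n<2k-2$ also remains undecided.

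\medskip

As in the work of Bombieri, De Giorgi and Giusti \cite{BDG}, we solve Dirichlet problems on large balls between two global barriers. A singular subsolution is easy to write down. The difficulty is to find one which lies below a supersolution. Both of our barriers are built from a homogeneous solution $U$ of $\sigma_k(D^2U)=0$ which vanishes on $E$ at a critical rate. Its degree is not explicit and is selected by shooting, as for the focusing solution of the porous medium equation \cite{AG}. For $k=3,4$ the function $U$ changes sign, and the barriers are separated by a positive solution of the linearized equation. For $k\geq5$ it vanishes on a second subspace, and the barriers are separated by a multiple of $U$.

\medskip

Section 2 contains facts on $\Gamma_k$ and reduces both theorems to the construction of barriers. The function $U$ is obtained in Section 3. The barriers are constructed in Section 4 for $k=3,4$ and in Section 5 for $k\geq5$.

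\section{Preliminaries}

Recall that $\Gamma_k$ is an open convex cone and a connected component of $\{\sigma_k>0\}$. Its closure contains the positive semi-definite matrices, and $\sigma_k^{1/k}$ is concave on it; see \cite{CNS,Wang}. In particular,
\begin{align}\label{Add}
M\in\Gamma_k,\ M'\in\overline\Gamma_k\quad\Longrightarrow\quad M+M'\in\Gamma_k,\quad \sigma_k(M+M')\geq\sigma_k(M).
\end{align}
The restriction of $M\in\Gamma_k$ to a hyperplane lies in $\Gamma_{k-1}$. Hence $M$ has positive trace on every subspace of dimension $n-k+1$.

\begin{lemm}\label{Cone}
Let $k<n$, let $M\in\partial\Gamma_k$ have rank at least $k$, and let $F=(\partial\sigma_k/\partial M_{ij})(M)$. Then $F$ is positive definite, $\sigma_j(M)>0$ for $j<k$, and $F:M'>0$ for all $M'\in\Gamma_k$.
\end{lemm}

\begin{proof}
Let $\lambda$ be the eigenvalue vector of $M$, and let $(\lambda|i)$ be $\lambda$ without its $i$-th entry. The eigenvalues of $F$ are $\sigma_{k-1}(\lambda|i)\geq0$. If one of them vanishes, then $\sigma_k(\lambda|i)=\sigma_k(\lambda)=0$. A real-rooted polynomial with two consecutive zero coefficients has all later coefficients zero. So $(\lambda|i)$ has at most $k-2$ nonzero entries, contrary to the rank assumption.

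Thus $F>0$ and $\sigma_{k-1}(M)>0$, and Maclaurin's inequalities give $\sigma_j(M)>0$ for $j<k$. Finally, $M'\mapsto F:M'$ is a nonzero linear functional which is nonnegative on the open cone $\Gamma_k$ by (\ref{Add}). It is therefore positive there.
\end{proof}

Adding variables on which a function does not depend preserves admissibility and $\sigma_k$. So it suffices to prove our theorems when $k=m+1$, $n=m+d$ and
\begin{align*}
\text{(I)}\ \ (m,d)=(2,5),\qquad \text{(II)}\ \ (m,d)=(3,4),\qquad \text{(III)}\ \ m=d\geq4.
\end{align*}
We assume this from now on and put $\ell=d-2$. In all three cases,
\begin{align}\label{Super}
(m-1)\ell>2,\qquad\text{equivalently}\qquad \gamma:=2-\frac2k>\frac d{d-1}.
\end{align}
Write $X=(x,z)\in\R^m\times\R^d$ and
\begin{align*}
s=|x|,\quad t=|z|,\quad r=|X|,\quad \xi=\log\frac ts,\quad w=e^{2\xi}.
\end{align*}
Let $E=\{x=0\}$ and $\tilde E=\{z=0\}$. Put $Z=E$ in cases (I), (II) and $Z=E\cup\tilde E$ in case (III). The projections onto the two factors are $\Pi_x$ and $\Pi_z$. We write $f\asymp g$ if $f/g$ lies between two positive constants.

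\begin{lemm}\label{Large}
For $M$ in a compact set of matrices with positive trace on $E$, we have $M+\Lambda\Pi_x\in\Gamma_k$ for all large $\Lambda$. In case (III) the same holds with $\tilde E$ and $\Pi_z$.
\end{lemm}

\begin{proof}
As a polynomial in $\Lambda$, $\sigma_j(M+\Lambda\Pi_x)$ has leading term $\binom mj\Lambda^j$ for $j\leq m$, and $\Lambda^m\,\mathrm{tr}(M|_E)$ for $j=k$.
\end{proof}

The Hessian of a function $f(s,t)$ consists of the eigenvalue $f_s/s$ with multiplicity $m-1$, the eigenvalue $f_t/t$ with multiplicity $d-1$, and the $2\times2$ Hessian in $(s,t)$. Summing principal minors,
\begin{align}\label{Minors}
\sigma_k(D^2f)=\Big(\frac{f_s}s\Big)^{m-1}\big(f_{ss}\Delta_zf-f_{st}^2\big)+\mathcal R,
\end{align}
where $\mathcal R$ collects the minors with at least two $z$-directions.

A prime will denote $d/d\xi$. We write $f\simeq s^it^j$ if $f=s^it^jg(\xi)$, where $g-c$, $g'$ and $g''$ are $O(e^{-2\xi})$ as $\xi\to\infty$ for some $c>0$. For such $f$ we have $\mathcal R=O(f^ks^{2-2m}t^{-4})$, so
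\begin{align}\label{Power}
\sigma_k(D^2f)=\frac{f^k}{s^{2m}t^2}\Big(i^mj\big(\ell(i-1)-j\big)+O(e^{-2\xi})\Big).
\end{align}

The singularity will come from the following variant of Pogorelov's function.

\begin{lemm}\label{Pog}
For large $\Lambda$, the functions $h_0=s^\gamma r^{2-\gamma}+\Lambda s^2$ and $h=h_0+s$ are admissible in $\R^n\setminus E$, with $\sigma_k\geq c>0$.
\end{lemm}

\begin{proof}
Let $f=s^\gamma r^{2-\gamma}\simeq s^\gamma t^{2/k}$. By (\ref{Super}) and (\ref{Power}), $\sigma_k(D^2f)\geq c$ for large $\xi$. There $D^2f$ is positive definite on $\partial_t^\perp$. Hence $D^2f+\theta\,\partial_t\otimes\partial_t$ has positive $\sigma_k$ for all $\theta\geq0$ and is positive definite for large $\theta$. It follows that $D^2f\in\Gamma_k$.

Where $\xi$ is bounded above, $D^2f$ ranges over a compact set and $\Delta_zf>0$, so Lemma \ref{Large} applies. Since $s$ and $s^2$ are convex, (\ref{Add}) completes the proof.
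\end{proof}

We use two classical results. On a ball, $\sigma_k(D^2u)=1$ has a smooth admissible solution for any smooth boundary values \cite{CNS}. For a smooth admissible solution, the gradient on a compact subset is bounded in terms of $\sup|u|$ and the distance to the boundary \cite{Tr}, \cite[Theorem 3.2]{CW}.

\begin{lemm}\label{Barriers}
Suppose that $\underline u\leq\overline u$ are continuous functions on $\R^n$ with polynomial growth, and that for some $c_0>0$:
\begin{enumerate}
\item every $C^2$ function touching $\underline u$ from above is admissible with $\sigma_k\geq c_0$ at the contact point;
\item $\overline u$ is constant on $Z$, and outside $Z$ it is $C^2$ with $D^2\overline u\notin\Gamma_k$;
\item $\underline u=0$ on $E$, and $\underline u\geq c_0s$ in a neighbourhood of $E$.
\end{enumerate}
Then Theorems \ref{Main} and \ref{Balls} hold.
\end{lemm}

\begin{proof}
Multiplying both functions by a constant, we may take $c_0=2$. Let $u_j$ be the smooth admissible solution in $B_j$ with smooth boundary values between $\underline u$ and $\underline u+1/j$. By (1), $\underline u-u_j$ has no interior maximum.

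Neither has $u_j-\overline u$. At a maximum outside $Z$ we would get $D^2\overline u\geq D^2u_j\in\Gamma_k$. A maximum on $Z$ is impossible because $u_j$ is strictly subharmonic on every $d$-dimensional subspace. This last fact also gives $u_j\leq1/j$ on $E$. Thus
\begin{align*}
\underline u\leq u_j\leq\overline u+1/j\ \text{ in }B_j,\qquad 0\leq u_j\leq 1/j\ \text{ on }E\cap B_j.
\end{align*}
By the gradient estimate, a subsequence converges locally uniformly to a locally Lipschitz viscosity solution $u$. It satisfies $\underline u\leq u\leq\overline u$ and $u=0$ on $E$, which gives Theorem \ref{Main}. Since $u$ is not differentiable at $0$, the same subsequence, relabelled and restricted to $B_j$, gives Theorem \ref{Balls}.
\end{proof}

\section{A homogeneous solution}

Both constructions rest on the next lemma. The exponents in (2) are those for which the leading term in (\ref{Power}) vanishes.

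\begin{lemm}\label{U}
There are a number $\nu$, with $\nu>2$ in cases (I), (II) and $\nu>1$ in case (III), and a continuous function $U(s,t)$, homogeneous of degree $\nu+1$, with the following properties.
\begin{enumerate}
\item $U=0$ on $Z$. Outside $Z$, $U$ is $C^2$, and $D^2U\in\partial\Gamma_k$ has rank at least $k$.
\item $U\simeq s^\alpha t^\beta$, where $\alpha=1+\frac\nu{d-1}$ and $\beta=\ell(\alpha-1)$.
\item In cases (I), (II), $U$ is analytic outside $E$ and changes sign. In case (III), $U(s,t)=U(t,s)>0$ outside $Z$.
\end{enumerate}
\end{lemm}

\begin{proof}
We regard $\nu$ as a parameter in $[\nu_0,\infty)$, where $\nu_0=2$ in cases (I), (II) and $\nu_0=1$ in case (III).

\medskip

{\bf Step 1:} Reduction to a first order equation.

Write $\rho^{[j]}$ for $j$ entries equal to $\rho$. Let $M_0=\mathrm{diag}(\rho^{[m-1]},\nu\rho,1^{[d-1]},\nu)$, $P=\sigma_k(M_0)$ and
\begin{align*}
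A_0&=\sigma_{k-1}(\rho^{[m-1]},\nu\rho,1^{[d-1]}),&Q_0&=\sigma_k(\rho^{[m-1]},\nu\rho,1^{[d]})=P-(\nu-1)A_0,\\
A_1&=\sigma_{k-1}(\rho^{[m-1]},1^{[d-1]},\nu),&Q_1&=\sigma_k(\rho^{[m]},1^{[d-1]},\nu)=P-(\nu-1)\rho A_1.
\end{align*}
With $\Omega=P/(A_0+wA_1)$, consider
\begin{align}\label{ODE}
\rho'=(w+\rho)\Omega-(\nu-1)\rho=\frac{\rho Q_0+wQ_1}{A_0+wA_1}.
\end{align}
In terms of $e_j=\sigma_j(\rho^{[m-1]},1^{[d-1]})$, this reads
\begin{align}\label{ODE2}
\rho'=\rho+\frac{(w+\rho)e_k+\nu(w+\rho^2)e_{k-1}}{(1+w)e_{k-1}+\nu(w+\rho)e_{k-2}}.
\end{align}

Given a solution $\rho$, let $b>0$ solve $b'=(\nu-1-\Omega)b$, and put
\begin{align*}
U=\frac{s^{\nu+1}\,b\,(\rho+w)}{\nu+1}.
\end{align*}
Then $(\rho b)'=w\Omega b$. On $\{s=1\}$ we obtain $U_t=tb$, $U_s=\rho b$ and $U_{st}=t\Omega b$. By homogeneity of $U_s$ and $U_t$,
\begin{align*}
D^2U=b\,(M_0-\Omega\,v\otimes v),\qquad v=t\partial_s-\partial_t,
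\end{align*}
where the entries $\nu\rho$ and $\nu$ of $M_0$ belong to $\partial_s$ and $\partial_t$. Now
\begin{align*}
\sigma_k(M_0-\theta\,v\otimes v)=P-\theta(A_0+wA_1).
\end{align*}
So whenever $M_0\in\Gamma_k$, we have $P,A_0,A_1>0$ and $D^2U\in\partial\Gamma_k$.

In case (III), we solve (\ref{ODE}) for $w\geq1$ with $\rho=1$ at $w=1$. Then $\rho$ is increasing and $M_0$ is positive definite. Since $U_s=U_t$ on $\{s=t\}$, the even reflection of $U$ across $\{s=t\}$ is $C^2$. The rank of $D^2U$ is at least $2d-2\geq k$.

In cases (I), (II), we have $d\geq k$, so $(\rho^{[m-1]},\nu\rho,1^{[d]})\in\Gamma_k$ at $\rho=0$. Let $\rho_0<0$ be the largest zero of $Q_0$, at which this vector leaves $\Gamma_k$. Its trace is positive, so $\rho_0\geq-n/\nu$. By Lemma \ref{Cone}, $A_0$ and $\partial_\rho Q_0$ are positive at $\rho_0$. Hence $M_0\in\Gamma_k$ and $Q_1>0$ for all $\rho\geq\rho_0$.

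In the variable $w$, the left side of (\ref{ODE}) is $2w\,d\rho/dw$. The right side vanishes at $(w,\rho)=(0,\rho_0)$ and has negative $\rho$-derivative there. By the Briot-Bouquet theorem \cite[Chapter 11]{Hille}, there is a unique solution analytic in $w$ with $\rho=\rho_0$ at $w=0$, and it depends continuously on $\nu$. Since $Q_1(\rho_0)>0$, it satisfies $\rho>\rho_0$ for $w>0$.

At $w=0$ we have $\Omega=\nu-1$, so $b$ is analytic in $w$ too. Thus $U$ is analytic outside $E$ and negative on $\tilde E\setminus\{0\}$. For $t>0$, the eigenvalue $U_t/t>0$ has multiplicity at least $d-1$ and $U_{st}\neq0$. For $t=0$, it has multiplicity $d$. So the rank of $D^2U$ is at least $d\geq k$.

In all cases $|\rho'|\leq C(1+|\rho|)$, so the solution exists for all large $w$.

\medskip

{\bf Step 2:} The behaviour as $\xi\to\infty$.

Let $q=\rho/w$ and $\bar\nu=d-1+\nu$. As $\rho\to\infty$, the polynomials $Q_0,Q_1,A_0,\rho A_1$ are equal to $\rho^m(1+O(1/\rho))$ times $d\nu,\bar\nu,\nu,\bar\nu$ respectively, uniformly in $\nu\geq1$. Therefore, for $\rho\geq1$,
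\begin{align}\label{q}
\frac{q'}q=\frac{\ell\nu\,(q-q_*)}{\nu q+\bar\nu}+O\Big(\frac1\rho\Big),\qquad q_*=\frac{\bar\nu}{\ell\nu},
\end{align}
uniformly in $q$ and $\nu$. Fix a small $\epsilon>0$. For $w$ large, locally uniformly in $\nu$, it follows that $q'>0$ if $q\geq q_*+\epsilon$ and $q'<0$ if $q=q_*-\epsilon$. Hence the disjoint sets
\begin{align*}
S_-=\{\nu:\limsup_{\xi\to\infty}q<q_*\},\qquad S_+=\{\nu:\liminf_{\xi\to\infty}q>q_*\}
\end{align*}
are open in $[\nu_0,\infty)$, and $q\to q_*$ if $\nu$ lies in neither.

For such $\nu$, (\ref{q}) has the form $(q-q_*)'=\kappa(\xi)(q-q_*)+O(e^{-2\xi})$ with $\kappa\geq c>0$. Integrating from infinity shows that $q-q_*$ and $q'$ are $O(e^{-2\xi})$. Since $tU_t/U=(\nu+1)/(1+q)$ and $(\nu+1)/(1+q_*)=\beta$, we obtain (2). In particular, $U$ extends continuously by zero to $Z$.

By connectedness, it remains to show that $\nu_0\in S_-$ and $S_+\neq\emptyset$.

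\medskip

{\bf Step 3:} $\nu_0\in S_-$.

In case (I) with $\nu=2$, we have $q_*=1$ and
\begin{align*}
A_0&=2\rho^2+12\rho+6,&Q_0&=10\rho^2+30\rho+10,\\
A_1&=6\rho+14,&Q_1&=6\rho^2+28\rho+16.
\end{align*}
Thus $\rho_0<-\frac13$. On the half-line $\rho=y-\frac13$, $w=\frac32y$, $y\geq0$,
\begin{align*}
2y(A_0+wA_1)-\rho Q_0-wQ_1=3y^3+\tfrac43y^2+\tfrac19y+\tfrac{10}{27}>0.
\end{align*}
This says $\rho'<2y=\frac23w'$ there. The solution starts below the half-line and so stays below it. Hence $q<\frac23$.

In case (II) with $\nu=2$, we have $q_*=\frac54$ and
\begin{align*}
A_0&=2\rho^3+15\rho^2+12\rho+1,&Q_0&=8\rho^3+30\rho^2+16\rho+1,\\
A_1&=5\rho^2+18\rho+7,&Q_1&=5\rho^3+27\rho^2+21\rho+2.
\end{align*}
Thus $\rho_0<-\frac1{16}$. On the half-line $\rho=y-\frac1{16}$, $w=y$, $y\geq0$,
\begin{align*}
2y(A_0+wA_1)-\rho Q_0-wQ_1=y^4+\tfrac{159}{16}y^3+\tfrac{983}{256}y^2+\tfrac{1969}{4096}y+\tfrac{59}{8192}>0.
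\end{align*}
As before, $q<1$.

In case (III) with $\nu=1$, we have $Q_0=Q_1=P$, and Euler's identity gives $d(A_0+\rho A_1)=kP$. On $\{\rho=w\}$ this yields $\rho'=2wd/k<w'$. Hence $q\leq1<q_*$.

\medskip

{\bf Step 4:} Large $\nu$ belong to $S_+$.

Consider first cases (I), (II), and let $2n/\nu\leq w\leq1$. Since $\rho\geq-n/\nu$, we have $w+\rho\asymp w+|\rho|$. Moreover $e_{k-1}\asymp e_{k-2}\geq c$, with $e_k\geq0$ if $\rho\geq0$ and $e_k\geq-C$ if $\rho\leq0$. By (\ref{ODE2}),
\begin{align*}
\rho'\geq\rho+c\,\frac{w+\rho^2}{w+|\rho|}
\end{align*}
for large $\nu$, with $c$ independent of $\nu$. Then $y=\rho/\sqrt w$ satisfies
\begin{align*}
y'\geq c\,\frac{1+y^2}{1+|y|}\geq \frac c2,
\end{align*}
and $y\geq-1$ at $w=2n/\nu$. So the value of $\rho=q$ at $w=1$ tends to infinity with $\nu$. By (\ref{q}), there is $K>2$, independent of $\nu$, such that $q'>0$ whenever $q\geq K$ and $w\geq1$. As $q_*\leq2$, we conclude that $\nu\in S_+$ for large $\nu$.

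In case (III), put $R_d=e_d/e_{d-1}$. Since $e_j$ is the coefficient of $y^j$ in $((1+\rho y)(1+y))^{d-1}$, Cauchy's formula on $|y|=\rho^{-1/2}$ gives
\begin{align*}
R_d=\sqrt\rho\ \frac{\int_0^\pi(\rho+1+2\sqrt\rho\cos\theta)^{d-1}\cos\theta\,d\theta}{\int_0^\pi(\rho+1+2\sqrt\rho\cos\theta)^{d-1}\,d\theta}.
\end{align*}
By Chebyshev's integral inequality, $R_d$ is nondecreasing in $d$. Hence
\begin{align*}
R_d\geq R_4=\frac{3\rho(\rho^2+3\rho+1)}{\rho^3+9\rho^2+9\rho+1}.
\end{align*}
Also $R_d$ is bounded for $\rho\geq1$. Consider the curve
\begin{align*}
w=\phi(\rho)=\frac{3\rho(\rho+1)}{2(\rho+2)},\qquad\rho\geq1,
\end{align*}
which starts at the initial point of the solution. On this curve, (\ref{ODE2}) gives
\begin{align*}
\frac{\rho'}\rho\geq1+\frac{T}{1+C/\nu},\qquad T=\frac{3(2\rho^2+7\rho+3)(\rho^2+3\rho+1)}{(5\rho+7)(\rho^3+9\rho^2+9\rho+1)}.
\end{align*}
The inequality $(\log\phi(\rho))'>2=(\log w)'$ is equivalent to
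\begin{align*}
\frac{\rho'}\rho>1+T_0,\qquad T_0=\frac{\rho^2+2\rho+2}{\rho^2+4\rho+2}.
\end{align*}
Over the product of the two denominators, the numerator of $T-T_0$ is
\begin{align*}
\rho^6+\rho^5+24\rho^4+50\rho^3-2\rho^2-18\rho+4,
\end{align*}
which is positive for $\rho\geq1$. Also $T/T_0\to\frac65$ as $\rho\to\infty$. Thus $\inf T/T_0>1$, and for large $\nu$ the solution satisfies $w\leq\phi(\rho)$. This gives $q>\frac23$, whereas $q_*\to1/\ell\leq\frac12$ as $\nu\to\infty$. So $\nu\in S_+$ for large $\nu$.
\end{proof}

Put $W=s^\alpha r^\beta$. Then $|U|\leq CW$ everywhere, and $U\asymp W$ for large $\xi$. Since $\nu>1$, (\ref{Super}) gives $\frac{2\alpha}{\nu+1}\leq\frac d{d-1}<\gamma$. Consequently,
\begin{align}\label{hW}
0\leq h\leq C(1+s^\gamma r^{2-\gamma})\leq C\big(1+W^{\frac2{\nu+1}}\big).
\end{align}

\section{The cases $k=3$ and $k=4$}

Here we treat cases (I) and (II). In view of Lemma \ref{Barriers}, we need the following.

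\begin{prop}\label{Low}
In cases (I) and (II), there are $\underline u,\overline u$ as in Lemma \ref{Barriers}.
\end{prop}

Let $F^{ij}=(\partial\sigma_k/\partial M_{ij})(D^2U)$ and $L=F^{ij}\partial_{ij}$. By Lemma \ref{Cone}, $L$ is elliptic outside $E$. Moreover $LU=k\sigma_k(D^2U)=0$. Put $N=W^ms^{-2m}r^{-2}$.

\begin{lemm}\label{Psi}
There are $\mu\in(0,\nu+1)$ and a function $\psi(s,t)$, homogeneous of degree $\mu$, which is smooth and positive outside $E$ and satisfies $L\psi=0$. Moreover,
\begin{align*}
\psi\simeq s^{\alpha_1}t^{\beta_1},\qquad\alpha_1=\frac{\mu+\ell}{d-1},\quad\beta_1=\ell(\alpha_1-1),
\end{align*}
and $F^{ij}\psi_i\psi_j\geq cN\psi^2$.
\end{lemm}

\begin{proof}
Linearize (\ref{Minors}) at $U\simeq s^\alpha t^\beta$. The main term is
\begin{align*}
\Big(\frac{U_s}s\Big)^{m-1}\big(U_{ss}\Delta_zf+f_{ss}\Delta_zU-2U_{st}f_{st}\big).
\end{align*}
Using $\beta=\ell(\alpha-1)$, we find for $f=s^it^j$ that
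\begin{align}\label{Indicial}
Lf=\alpha^m(\alpha-1)\frac{U^mf}{s^{2m}t^2}\Big((j-\ell i)(j-\ell i+\ell)+O(e^{-2\xi})\Big),
\end{align}
and the same holds for $f\simeq s^it^j$. By the same computation, for $f=s^\mu g(\xi)$ the equation $Lf=0$ is a linear ODE. Its coefficients differ by $O(e^{-2\xi})$ from those of
\begin{align*}
(\partial_\xi-j_+)(\partial_\xi-j_-)g=0,\qquad j_+=\frac{\ell\mu}{d-1},\quad j_-=\frac{\ell(\mu-1)}{d-1}.
\end{align*}
In the variable $w$, this ODE has a regular singular point at $w=0$ with exponents $0$ and $1-d/2$. Let $g_\mu$ be the solution which is analytic at $w=0$ and equals $1$ there. It depends continuously on $\mu$. As long as $g_\mu>0$, the function $y=g_\mu'/g_\mu$ satisfies
\begin{align*}
y'=-(y-j_+)(y-j_-)+O(e^{-2\xi})(1+|y|).
\end{align*}
Fix a small $\epsilon>0$ and let $\xi$ be large. If $y>j_-+\epsilon$, this inequality persists. If $y<j_--\epsilon$, then $y$ reaches $-\infty$ at a finite $\xi$, where $g_\mu$ changes sign.

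Hence the set of $\mu$ with $g_\mu>0$ and $\liminf y>j_-$ is open, and so is the set of $\mu$ for which $g_\mu$ changes sign. The first contains $0$, as $g_0=1$. The second contains $\nu+1$, as $s^{\nu+1}g_{\nu+1}$ is a multiple of $U$. So some $\mu\in(0,\nu+1)$ lies in neither set. For this $\mu$ we have $g_\mu>0$ and $y\to j_-=\beta_1$. As in Step 2 of Lemma \ref{U}, $y-j_-$ and $y'$ are $O(e^{-2\xi})$. We take $\psi=s^\mu g_\mu$.

Finally, $2F^{ij}\psi_i\psi_j=L(\psi^2)$. For $f=\psi^2$, the bracket in (\ref{Indicial}) is $2\ell^2+O(e^{-2\xi})$. This gives the last inequality for large $\xi$. Elsewhere it follows from homogeneity, since $F>0$ and $D\psi\neq0$.
\end{proof}

Fix a cone $\mathcal C=\{s<\epsilon_1t\}$ on whose closure $U\asymp W$. Let $\mathcal D=B_1\cup\mathcal C$. We multiply $\psi$ by a constant so that $\psi\geq4$ outside $\mathcal D$, and we set
\begin{align*}
\mathcal O=\{\psi>1\}\cup\{U>1\}.
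\end{align*}
The open sets $\mathcal D$ and $\mathcal O$ cover $\R^n$, and $\overline{\mathcal O}$ does not meet $E$.

\begin{lemm}\label{Outer}
There are $\delta,\epsilon\in(0,\frac1{16})$ such that $U+\epsilon\psi-\epsilon^{3/2}\psi^{1-\delta}$ is admissible in $\mathcal O$, with $\sigma_k\geq c>0$.
\end{lemm}

\begin{proof}
Put $\tau=sr^\ell$. Then
\begin{align*}
W=\tau^\alpha r^{-\ell},\qquad\psi\asymp\tau^{\alpha_1}r^{-\ell},\qquad0<\alpha_1<\alpha.
\end{align*}
So in $\mathcal O$ we have $r\geq c$ and $cr^{\ell/\alpha}\leq\tau\leq r^{\ell+1}$. It follows that $\psi/W\leq Cr^{-\kappa}$ for some $\kappa>0$, and that $cr^{-\ell}\leq\psi\leq Cr^\mu$. Next,
\begin{align*}
N\psi\asymp\tau^{e}\,r^{(m-1)\ell-2},\qquad e=m(\alpha-2)+\alpha_1.
\end{align*}
If $e\geq0$, this is at least a positive power of $r$ by (\ref{Super}). If $e<0$, the same is true, because $\tau\leq r^{\ell+1}$ and
\begin{align*}
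(\ell+1)e+(m-1)\ell-2=m(\nu-1)+\mu-2>0.
\end{align*}
This is where $\nu>2$ is needed. We can therefore fix a small $\delta$ such that
\begin{align}\label{delta}
\psi^{1+\delta}+\psi^{1-\delta}\leq CW,\qquad N\psi^{1-\delta}\geq c\qquad\text{in }\mathcal O.
\end{align}

Let $S=s\Pi_x+r\Pi_z$. By homogeneity and the asymptotics of $U$ and $\psi$,
\begin{align*}
|SD^2U\,S|\leq CW,\qquad|SD\psi|+|SD^2\psi\,S|\leq C\psi.
\end{align*}
Each principal $k\times k$ minor of $S$ is at least $s^mr$. Expanding minors, we get
\begin{align*}
\big|\sigma_k(D^2U+M)-F:M\big|\leq\frac{CN}W\,|SMS|^2\qquad\text{if }|SMS|\leq W.
\end{align*}
Let $V=\epsilon\psi-\epsilon^{3/2}\psi^{1-\delta}$. By Lemma \ref{Psi},
\begin{align*}
LV=\epsilon^{3/2}\delta(1-\delta)\psi^{-1-\delta}F^{ij}\psi_i\psi_j\geq c\epsilon^{3/2}N\psi^{1-\delta}.
\end{align*}
Also $|SD^2V\,S|\leq C\epsilon(\psi+\psi^{1-\delta})$. For small $\epsilon$ and $0<\theta\leq1$, (\ref{delta}) now yields
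\begin{align*}
\sigma_k(D^2U+\theta D^2V)\geq\theta\,(c\epsilon^{3/2}-C\epsilon^2)N\psi^{1-\delta}\geq\theta c'\epsilon^{3/2}>0.
\end{align*}
By Lemma \ref{Cone}, the matrix $D^2U+\theta D^2V$ lies in $\Gamma_k$ for small $\theta>0$. As $\Gamma_k$ is a component of $\{\sigma_k>0\}$, it does so up to $\theta=1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Low}]
By (\ref{hW}), $h-U\leq K$ on $\overline{\mathcal D}$ for some $K\geq1$. Let $\eta=\epsilon/(2K)$ and
\begin{align*}
v_1=(1-\eta)U+\eta h,\qquad v_2=U+\epsilon(\psi-2)-\epsilon^{3/2}\psi^{1-\delta}.
\end{align*}
By (\ref{Add}) and Lemma \ref{Pog}, $v_1$ is admissible outside $E$ with $\sigma_k\geq c$. By Lemma \ref{Outer}, the same holds for $v_2$ in $\mathcal O$.

On $\partial\mathcal D$ we have $\psi\geq4$, so
\begin{align*}
v_2-v_1\geq\epsilon\big(\tfrac34\psi-2\big)-\eta K>0.
\end{align*}
On $\partial\mathcal O$ we have $\psi\leq1$ and $U\leq1$, so
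\begin{align*}
v_2-v_1\leq-\epsilon+\eta<0.
\end{align*}
Hence the function
\begin{align*}
\underline u=\begin{cases}v_1&\text{in }\mathcal D\setminus\mathcal O,\\
\max\{v_1,v_2\}&\text{in }\mathcal D\cap\mathcal O,\\
v_2&\text{in }\mathcal O\setminus\mathcal D\end{cases}
\end{align*}
is continuous, and it satisfies condition (1) of Lemma \ref{Barriers} outside $E$.

Near $E$ we have $\underline u=v_1$, $h\geq s$ and $|U|\leq Cs^\alpha r^\beta$ with $\alpha>1$. Thus $\underline u=0$ on $E$ and $\underline u\geq\eta s/2$ in a neighbourhood of $E$. This is condition (3). It also shows that no $C^2$ function touches $\underline u$ from above on $E$.

Finally, let $\overline u=U+\epsilon\psi+\eta K$. Then $\underline u\leq\overline u$, and $\overline u$ is continuous and constant on $E$. Outside $E$ we have $L\overline u=0$, so $D^2\overline u\notin\Gamma_k$ by Lemma \ref{Cone}.
\end{proof}

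\section{The case $k\geq5$}

We finish the proofs of Theorems \ref{Main} and \ref{Balls} by treating case (III).

\begin{prop}\label{High}
In case (III), there are $\underline u,\overline u$ as in Lemma \ref{Barriers}.
\end{prop}

\begin{proof}
Now $U$ vanishes on $\tilde E$ as well, so $\underline u$ has to be bounded there. We first modify $h$ near $\tilde E$. Then we absorb the resulting error by adding a convex function of $U$.

\medskip

{\bf Step 1:} Modification of $h$.

Choose $H(s)$, smooth for $s>0$, such that
\begin{align*}
H(s)=h(s,0)\ \text{ for }s\leq2,\qquad H(s)=c_1-c_2/s\ \text{ for }s\geq3,
\end{align*}
and $s^{d-1}\,dH/ds$ has positive derivative. This is possible for large $c_2$ since $d\geq4$. Then $H$ is nonnegative, bounded and strictly subharmonic in $x$.

Let $\zeta_1(s),\zeta_2(s)$ be smooth functions with values in $[0,1]$. We take $\zeta_1=1$ for $s\leq2$ and $\zeta_1=0$ for $s\geq3$. We take $\zeta_2=0$ for $s\leq1$ and $\zeta_2=1$ for $s\geq2$. With $\tilde h_0(s,t)=h_0(t,s)$, define
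\begin{align*}
h_1=H+\zeta_1\big(h(s,t)-h(s,0)\big)+\zeta_2\big(\Lambda_1t^2+\tilde h_0\big).
\end{align*}
We claim that, for large $\Lambda_1$ and then small $\epsilon_2\in(0,\frac12)$, $h_1$ is admissible with $\sigma_k\geq c$ in $\{0<t<\epsilon_2s\}$.

For $s\leq1$ we have $h_1=h$, and there is nothing to prove.

For $s\geq3$, the matrices $D^2H$ are bounded, and the matrices $D^2H/|D^2H|$ form a compact set with positive trace on $\tilde E$. By Lemma \ref{Large}, $H+\Lambda_1t^2$ is admissible for large $\Lambda_1$. The claim follows from (\ref{Add}) and Lemma \ref{Pog} applied to $\tilde h_0$.

For $1\leq s\leq3$ and $t\to0$,
\begin{align*}
D^2h_1=M(x)+2\Lambda_1\zeta_2\Pi_z+\zeta_2D^2\tilde h_0+O(t^{\gamma-1}),
\end{align*}
where $M(x)$ is the Hessian of $H+\zeta_1(h(s,t)-h(s,0))$ at $(x,0)$. It has positive trace on $\tilde E$, and it equals $D^2h(x,0)\in\Gamma_k$ for $s\leq2$. By Lemma \ref{Large}, $M(x)+2\Lambda_1\zeta_2\Pi_z$ ranges over a compact subset of $\Gamma_k$ if $\Lambda_1$ is large. Together with (\ref{Add}), this proves the claim.

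Let $\chi(t/s)$ be a smooth cutoff with values in $[0,1]$, equal to $1$ for $t\leq s/2$ and to $0$ for $t\geq s$. Put
\begin{align*}
h_2=\chi h_1+(1-\chi)h,\qquad\mathcal K=\{\epsilon_2s\leq t\leq s,\ s\geq1\}.
\end{align*}
Then $h_2=h$ if $s\leq1$ or $t\geq s$. Outside $Z\cup\mathcal K$, the function $h_2$ is admissible with $\sigma_k\geq c$. On $\mathcal K$ its Hessian is bounded, since for large $r$ it is a sum of homogeneous functions of degree at most two.

On $\{t\geq s\}$ we have $U\asymp W$. On $\{t\leq s\}$ we have $h_2\leq C(1+t^\gamma r^{2-\gamma})$. So (\ref{hW}) and the symmetry of $U$ give
\begin{align}\label{h2}
0\leq h_2\leq C(1+U).
\end{align}

\medskip

{\bf Step 2:} The barriers.

Let $\delta=\frac{\nu-1}{\nu+1}$, and define $G$ by $G(0)=0$ and $dG/dU=2-(1+U)^{-\delta}$. Then $G$ is convex and $U\leq G(U)\leq2U$. Outside $Z$,
\begin{align*}
D^2\big(G(U)\big)=\frac{dG}{dU}\Big((1-\theta)D^2U+\theta M_1\Big),\qquad M_1=D^2U+\frac{DU\otimes DU}U,
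\end{align*}
where $\theta=U\frac{d^2G}{dU^2}/\frac{dG}{dU}\in(0,1)$. By Lemma \ref{Cone} and $DU\neq0$, we have $\sigma_k(M_1)>0$, so $M_1\in\Gamma_k$. In particular, $D^2(G(U))\in\overline\Gamma_k$.

On $\mathcal K$, homogeneity and compactness give $M_1-cr^{\nu-1}I\in\Gamma_k$. Also $\theta\geq cU^{-\delta}\geq cr^{1-\nu}$ there. Therefore
\begin{align*}
D^2\big(G(U)\big)-cI\in\overline\Gamma_k\quad\text{on }\mathcal K.
\end{align*}
For large $\Lambda_2$, it follows that $\underline u=\Lambda_2G(U)+h_2$ is admissible with $\sigma_k\geq c$ everywhere outside $Z$.

It remains to check condition (1) of Lemma \ref{Barriers} on $Z$. On $E$ we have $\underline u=0$, and $\underline u\geq h\geq s$ nearby. So no $C^2$ function touches $\underline u$ from above on $E$, and condition (3) holds.

Near a point $(x,0)\in\tilde E$ with $s\geq2$, we have $\underline u(x,z)\geq\underline u(x,0)+ct^\gamma$ with $\gamma<2$. Again there is no test function. Near a point of $\tilde E$ with $0<s<2$, we have $\underline u\geq h$ with equality on $\tilde E$. A test function for $\underline u$ is then one for $h$, and Lemma \ref{Pog} applies.

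By (\ref{h2}), $\underline u\leq\overline u:=\Lambda_3(1+U)$ for large $\Lambda_3$. This function satisfies condition (2) by Lemma \ref{U}.
\end{proof}

\begin{rema}
The solutions above are not semi-convex, so they do not contradict the conjecture in \cite{CY}. In cases (I) and (II), $u\leq-c|x|^{\nu+1}$ on $\tilde E$ for large $|x|$. In case (III), $u$ is bounded on $E\cup\tilde E$ and grows like $r^{\nu+1}$ on $\{s=t\}$.
\end{rema}

\end{document}
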